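\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{qsnonum}{Question}

\def\ZZ{\mathbb{Z}}
\def\RR{\mathbb{R}}
\def\cM{\mathcal{M}}
\def\cP{\mathcal{P}}
\def\cF{\mathcal{F}}
\def\cB{\mathcal{B}}
\def\cG{\mathcal{G}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\newcommand{\cdist}{\overline{\dist}}

\begin{document}

\title[Zero entropy and Hofer limits of integrable maps]{Zero-entropy Hamiltonian diffeomorphisms of surfaces are Hofer limits of integrable ones}
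\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Katok asked whether every conservative surface map of zero topological entropy is a limit of integrable maps. We answer this question affirmatively for the Hofer metric, on every compact surface: a Hamiltonian diffeomorphism has zero entropy if and only if it is a Hofer limit of Hamiltonian diffeomorphisms that preserve a Morse function. For pseudo-rotations of the sphere the approximating maps can be chosen conjugate to a single rotation, so pseudo-rotations are rigid in the Hofer metric.
\end{abstract}

\maketitle

\section{Introduction}

Integrable systems are the obvious source of conservative dynamics with zero topological entropy, and the Anosov--Katok method \cite{AK} produces many further examples as their limits. Katok asked whether in low dimensions \emph{all} zero-entropy conservative systems are limits of integrable ones \cite[Problem~1]{Ka}. Khanevsky \cite{Kh} proposed to compare autonomous, integrable and zero-entropy Hamiltonian maps of a surface in the Hofer metric. He showed that the first family is not dense in the second. Here we prove that the second is dense in the third, which settles Katok's question for this metric.

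\medskip

Let $(\Sigma,\omega)$ be a compact connected surface of area $1$. We write $\Ham(\Sigma)$ for the group of diffeomorphisms generated by smooth time-dependent Hamiltonians vanishing near $\partial\Sigma$, and $\dist_H$ for its Hofer metric. We call $g\in\Ham(\Sigma)$ \emph{integrable} if it preserves a Morse function that is locally constant on $\partial\Sigma$ and has no critical points there. This is more restrictive than the definition in \cite{Kh}, where the first integral is only required to be non-constant on open sets. Every ergodic measure of an integrable map lives on a finite graph, so the entropy vanishes. Thus the set $\Ham_{Int}(\Sigma)$ of integrable maps is contained in the set $\Ham_{Ent}(\Sigma)$ of zero-entropy maps. The latter is Hofer-closed by a theorem of Alves and Meiwes \cite{AM}.

\begin{qsnonum}
Is positive entropy the only obstruction to Hofer approximation by integrable maps?
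\end{qsnonum}

\begin{thm}\label{T:main}
For every compact surface $\Sigma$, the Hofer closure of $\Ham_{Int}(\Sigma)$ in $\Ham(\Sigma)$ equals $\Ham_{Ent}(\Sigma)$.
\end{thm}

The theorem follows from a statement that does not involve entropy. Up to conjugation and a small Hofer error, a Hamiltonian map is determined by the braid formed by finitely many of its periodic orbits, together with local data along them.

\begin{thm}\label{T:braid}
Let $\Sigma$ be closed and $f\in\Ham(\Sigma)$. Assume that
\begin{equation}\tag{R}\label{R}
\text{$0$ lies in the relative interior of the homological rotation set of $f$.}
\end{equation}
For every $\eps>0$ there are a finite $f$-invariant set $P$ and a map $\varphi\in\Ham(\Sigma)$, isotopic to $f$ relative to $P$, with the following property. If $g$ is obtained from $\varphi$ by a Hamiltonian isotopy that is stationary near $P$, however long, then for some diffeomorphism $h$ the map $h^{-1}gh$ is Hamiltonian and $\dist_H(f,h^{-1}gh)<\eps$.
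\end{thm}

Condition \eqref{R} is empty on the sphere. In positive genus we show that it follows from zero entropy.

\begin{cor}\label{C:pr}
Let $f\in\Ham(S^2)$ be a pseudo-rotation, that is, a map with exactly two periodic points, and let $\alpha$ be its rotation number. Then $f$ is a Hofer limit of Hamiltonian conjugates of the rotation by $2\pi\alpha$. In particular $\dist_H(f^n,\mathrm{id})\le\dist(n\alpha,\ZZ)$ for all $n$.
\end{cor}

The idea is to keep the map and to change the invariant area form. We move almost all of the area into small disks around $P$, after which any isotopy of the complement is cheap. The Hofer cost of moving the area is bounded by asymptotic linking numbers. We therefore need weighted periodic orbits that link with \emph{every} invariant measure almost as $\omega$ does, and we obtain them from a Weyl law and the minimax theorem. The construction gives no $C^0$ control, and we make no claim about Katok's question in the $C^r$ topologies.

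Section~\ref{S:Braids} realizes zero-entropy braids by integrable maps. Section~\ref{S:Hofer} contains the Hofer estimates and the input from spectral invariants, and Section~\ref{S:Link} finds the periodic orbits. In Section~\ref{S:Proof} we prove Theorem~\ref{T:braid} and treat the sphere. The remaining surfaces are handled in Section~\ref{S:Surf}.

\medskip

Related results: Bramham \cite{Br} proved that irrational pseudo-rotations of the disk are $C^0$-limits of periodic diffeomorphisms, not necessarily area-preserving. Le Calvez \cite{LC2} gave another proof, and Bramham and Zhang \cite{BZ} obtained much stronger approximations for generic rotation numbers. The analogue of the last assertion of Corollary~\ref{C:pr} for the spectral norm is due to Ginzburg and G\"urel \cite{GiGu}. The $C^0$ counterpart of \cite{Kh} is \cite{BK}. Zero-entropy maps of the sphere have a structure theory \cite{FH,LT}, which our proof for the sphere does not use.

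Several of our tools are borrowed. The relation between action and average linking goes back to Fathi and to Gambaudo and Ghys \cite{GG}. Proposition~\ref{P:dual} is a relative of Hutchings' mean action theorem \cite{Hu} and of the action--linking principle of \cite{BHS}. Differentiating a Weyl law along a family is the method of Irie \cite{Ir} and Prasad \cite{Pr}. Condition \eqref{R} is a relative form of Boyland's conjecture, for which see \cite{LT,Gu}. To verify it we use the strips and transverse intersections of \cite{LT,GLP}.

\section{Braids and integrable maps}\label{S:Braids}

Until Section~\ref{SS:boundary} the surface $\Sigma$ is closed. We identify non-negative $2$-forms with measures, and write $\cM(f)$ for the compact convex set of $f$-invariant probability measures.

Let $I$ be an isotopy from the identity to $f$, and let $I(x)$ be the trajectory of $x$. For a closed $1$-form $\xi$ put $F_\xi(x)=\int_{I(x)}\xi$, so that $dF_\xi=f^*\xi-\xi$. The \emph{rotation vector} $\rho(\mu)\in H_1(\Sigma;\RR)$ of an invariant signed measure is defined by $\langle\xi,\rho(\mu)\rangle=\int F_\xi\,d\mu$. Birkhoff averages of $F_\xi$ define the rotation vector $\rho(x)$ of a point. A change of $I$ translates the \emph{rotation set} $\rho(\cM(f))$. An area-preserving map is Hamiltonian if and only if $\rho(\omega)=0$ for some $I$, and we always use this normalization.

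Let $\cP(f)$ be the set of finitely supported $\nu\in\cM(f)$ with $\rho(\nu)=0$. It is non-empty, since $f$ has a contractible fixed point. Let $\Per_d(f)$ be the set of points of period at most $d$, and let $\cP_d(f)\subset\cP(f)$ consist of the measures supported on it.

\begin{dfn}
A map $\varphi\in\Ham(\Sigma)$ is \emph{rigid} at a finite invariant set $P$ if it permutes disjoint Darboux disks centered at the points of $P$ and acts by rotations in these coordinates. A \emph{thickening} of an invariant measure $\nu$ on $P$ is a smooth invariant $2$-form $b\ge0$ that is supported in these disks, is radial in each of them, and gives mass $\nu(\{p\})$ to the disk around $p$. A Hamiltonian is \emph{stationary near $P$} if at every time it is locally constant on a fixed neighborhood of $P$.
\end{dfn}

\begin{prop}\label{P:model}
Let $\varphi\in\Ham(\Sigma)$ be rigid at $P$, and suppose that $P$ carries a measure $\nu\in\cP(\varphi)$. Assume that the Nielsen--Thurston decomposition of $\varphi$ on $\Sigma\setminus P$ has no pseudo-Anosov piece. Then $g=\varphi\psi$ is integrable for some $\psi$ generated by a Hamiltonian stationary near $P$. The first integral can be chosen equal to the squared radius near each point of $P$.
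\end{prop}

\begin{proof}
\underline{Step 1:} the normal form. Let $\Delta$ be the union of small closed invariant disks around $P$. By the Nielsen--Thurston theorem \cite{FM} (or directly, if $\Sigma\setminus\Delta$ is a disk or an annulus), $\varphi$ is isotopic relative to $\Delta$ to a diffeomorphism $g_0$ of the following kind. The complement of $\Delta$ is divided into disjoint annuli $A_i$, which include collars of the disks, and remaining pieces on which a power of $g_0$ is the identity. The annuli are permuted, and in suitable coordinates $g_0$ is given on $A_i$ by $(s,\theta)\mapsto(s,\theta+a_i(s))$, with $a_i$ constant near the ends. Here an annulus whose sides are exchanged by its return map has been split into two annuli and a periodic piece. Twists around the disks are absorbed in the functions $a_i$ of the collars.

Choose a $g_0$-invariant area form $\omega_0$ of total area $1$ that equals $\omega$ near $\Delta$ and is independent of $\theta$ on the annuli.

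\underline{Step 2:} the flux. Join the identity to $g_0$ by a Hamiltonian isotopy to $\varphi$, followed by the isotopy relative to $\Delta$. Every point has a rotation vector under $g_0$. It is constant on each closed disk and on each closed periodic piece. On $A_i$ it equals a constant plus $\bar a_i(s)[A_i]$, where $\bar a_i$ is the average of the twist functions over the orbit of $A_i$ and $[A_i]$ is the class of the core. Since $\Sigma$ is connected, $\rho(x)$ is constant modulo the span $V$ of the classes $[A_i]$. As $\rho(\nu)=0$, all these vectors lie in $V$, and so does $\rho(\omega_0)$.

Adding a compactly supported function to $a_i$ preserves both $\omega_0$ and the isotopy class relative to $\Delta$. It changes $\rho(\omega_0)$ by an arbitrary multiple of $[A_i]$. We may therefore assume that $\rho(\omega_0)=0$.

By Moser's theorem there is $h$, isotopic to the identity relative to $\Delta$, with $h^*\omega_0=\omega$. Put $g=h^{-1}g_0h$ and $\psi=\varphi^{-1}g$. By Moser's theorem again, $\psi$ is joined to the identity by an area-preserving isotopy that fixes $\Delta$ and has zero flux. Such an isotopy becomes Hamiltonian after composition with a loop generated by closed $1$-forms. These forms may be chosen to vanish on $\Delta$, and then the resulting Hamiltonian is stationary near $P$.

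\underline{Step 3:} the integral. Take the squared radius on $\Delta$. On the annuli take functions of $s$ without critical points, chosen equivariantly and matching the squared radius along $\partial\Delta$. Extend to the periodic pieces and average over the finite cyclic group acting there. On a periodic piece the return map acts freely away from finitely many points. Make the function a non-degenerate radial one near those points, and perturb it to a Morse function on the quotient elsewhere. This gives a Morse function invariant under $g_0$, and its pullback by $h$ is invariant under $g$.
\end{proof}

\section{Hofer's metric and inflation of braids}\label{S:Hofer}

Our sign convention is $\iota_{X_H}\omega=dH$. A \emph{velocity} of a path $g_s$ in $\Ham(\Sigma)$ is a family of functions $K_s$ with $(Dg_s)^{-1}\partial_sg_s=X_{K_s}$. The length of the path is $\int\osc K_s\,ds$, where $\osc=\max-\min$, and $\dist_H$ is the infimum of lengths. We write $\cdist$ for the induced pseudo-distance between conjugacy classes under the identity component $\Symp_0(\Sigma)$ of the symplectomorphism group.

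Let $\varphi\in\Ham(\Sigma)$. Call an area form $\Omega$ \emph{admissible} if $\Omega\in\cM(\varphi)$ and $\rho(\Omega)=0$. Choose $h\in\Diff_0(\Sigma)$ with $h^*\Omega=\omega$ and put
\[
 \varphi^\Omega=h^{-1}\varphi h .
\]
This map belongs to $\Ham(\Sigma)$ and is well defined up to conjugation by $\Symp_0(\Sigma)$.

\begin{lem}\label{L:inflate}
{\rm(a)} Let $\Omega_0,\Omega_1$ be admissible, with $\Omega_1-\Omega_0=d\sigma$ and $\varphi^*\sigma-\sigma=dK$. Put $\Omega_s=\Omega_0+s\,d\sigma$. There is a smooth family $h_s\in\Diff_0(\Sigma)$ with $h_s^*\Omega_s=\omega$ such that $h_s^{-1}\varphi h_s$ has velocity $K\circ h_s$. Moreover
\[
 \cdist(\varphi^{\Omega_0},\varphi^{\Omega_1})\le\max_{m,m'\in\cM(\varphi)}\int K\,d(m-m')\le\osc K .
\]

{\rm(b)} Let $\varphi$ be rigid at $P$, let $b$ be a thickening of a measure $\nu\in\cP(\varphi)$ on $P$, and let $\Omega=\lambda\omega+(1-\lambda)b$ with $0<\lambda\le1$. The conjugacy class of $\varphi^\Omega$ does not depend on the radial profile of $b$. If $\psi$ is generated by a Hamiltonian $H_\tau$ that is locally constant near the support of $b$, then
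\[
 \cdist\bigl(\varphi^\Omega,(\varphi\psi)^\Omega\bigr)\le\lambda\int\osc H_\tau\,d\tau .
\]
\end{lem}

\begin{proof}
(a) Define $V_s$ by $\iota_{V_s}\Omega_s=-\sigma$ and solve $\partial_sh_s=V_s\circ h_s$, starting from any $h_0$ with $h_0^*\Omega_0=\omega$. Then $h_s^*\Omega_s=\omega$. For $g_s=h_s^{-1}\varphi h_s$ we have
\[
 (Dg_s)^{-1}\partial_sg_s=h_s^*(V_s-\varphi^*V_s).
\]
Since $\varphi$ preserves $\Omega_s$, the contraction of this field with $\omega$ is $h_s^*(\varphi^*\sigma-\sigma)=d(K\circ h_s)$. So the path has length $\osc K$.

Replacing $\sigma$ by $\sigma+du$ replaces $K$ by $K+u\circ\varphi-u$. For $u=\frac1n\sum_{0\le l<i<n}K\circ\varphi^l$ the new function is the Birkhoff average $\frac1n\sum_{i<n}K\circ\varphi^i$. Its oscillation tends to the stated maximum as $n\to\infty$.

(b) Two thickenings differ by the differential of a $\varphi$-invariant $1$-form, so (a) applies with $K=0$. The isotopy of $\psi$ is generated with respect to $\Omega$ by $\lambda H_\tau$.
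\end{proof}

To find periodic orbits we use Edtmair's elementary version of the spectral invariants of periodic Floer homology \cite{CPZ,EH}. For $H\in C^\infty(\RR/\ZZ\times\Sigma)$ let $\Spec_d(H)$ be the set of numbers $\int_\alpha H\,d\tau+\int_C\omega$. Here $\alpha$ is a collection of periodic orbits with multiplicities, of total period $d$, and $C$ is an integral $2$-chain in $\Sigma$ bounded by $\alpha$. This set has measure zero \cite{Ed}. By \cite[Theorems 1.6 and 1.10]{Ed}, for all large $d$ the numbers $c_d(H):=c_d^{\mathrm{id}}(H,0)$ are finite and have the following properties:
\begin{itemize}
\item $c_d(H)\in\Spec_d(H)$;
\item $c_d$ is $C^0$-continuous, and $H\le H'$ implies $c_d(H)\le c_d(H')$;
\item $e_d(H):=\frac1dc_d(H)-\iint H\,\omega\,d\tau$ tends to $0$ as $d\to\infty$ (the Weyl law).
\end{itemize}

\begin{prop}\label{P:Weyl}
There are functions $E_d\colon\Ham(\Sigma)\to[0,\infty)$ that are $1$-Lipschitz for $\cdist$, tend pointwise to $0$, and have the following property. Let $g_s$, $s\in[0,1]$, be a smooth path with velocity $K_s$ of zero mean. If $\int K_s\,d\nu\ge a$ for all $s$ and all $\nu\in\cP_d(g_s)$, then $a\le E_d(g_0)+E_d(g_1)$.
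\end{prop}

\begin{proof}
A continuous function on an interval with values in a set of measure zero is constant. The spectrum is unchanged under homotopies of normalized Hamiltonians with fixed time-one map, and under conjugation. It is translated by $d\int u$ when a function $u(\tau)$ is added to $H$. Hence $e_d$ descends to a $\Symp_0$-invariant function on the universal cover of $\Ham(\Sigma)$. By monotonicity it changes along a path by at most the length of the path. The group $\pi_1\Ham(\Sigma)$ is finite \cite{Po}. Let $E_d(g)$ be the maximum of $|e_d|$ over the lifts of $g$.

Lift the given path. It suffices to show that the Lipschitz function $s\mapsto e_d(g_s)$ has lower right derivative at least $a$. Fix $s$ and write $g=g_s$, $K=K_s$.

The orbits in $\Per_d(g)$ have only finitely many rotation vectors $v_i$. Let $a_i$ be the infimum of the averages of $K$ over those with vector $v_i$. By hypothesis $\sum\lambda_ia_i\ge a$ for every probability vector with $\sum\lambda_iv_i=0$. Linear programming duality gives a closed form $\xi$ with $a_i+\langle\xi,v_i\rangle\ge a$ for all $i$. Adding an exact form to $\xi$, we can replace $K'=K+F_\xi$ by its Birkhoff average over $d!$ steps. Then $K'\ge a$ on $\Per_d(g)$. The mean of $K'$ is zero because $\rho(\omega)=0$.

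Let $h_t$ be the flow of the field $V$ with $\iota_V\omega=-\xi$. By the computation in Lemma~\ref{L:inflate}, the path $h_t^{-1}g_{s+t}h_t$ has velocity $K'$ at $t=0$. Writing $\phi^t_{K'}$ for the flow of $K'$, we get
\[
 e_d(g_{s+t})=e_d(g\phi_{K'}^t)+o(t).
\]
Given $a'<a$, choose a smooth $K''\le K'$ equal to $a'$ near the compact set $\Per_d(g)$. For small $t$ the map $g\phi^t_{K''}$ has the same orbits of period at most $d$ as $g$. The spectrum of the concatenated Hamiltonian is thus translated by $dta'$, and so is $c_d$. Monotonicity now gives $e_d(g\phi^t_{K'})\ge e_d(g)+ta'$ for small $t>0$.
\end{proof}

\section{Linking of invariant measures}\label{S:Link}

\subsection{The linking function.}
Fix a complex structure on $\Sigma$, and normalize $d^c$ by $d^c\log|z|=d\arg z$. Let $\cG(x,y)$ be the symmetric Green function, $dd^c\cG(\cdot,y)=\delta_y-\omega$. In a holomorphic chart it is $\frac1{2\pi}\log|x-y|$ plus a smooth function. Put $\eta=d^c\cG$, a $1$-form on the complement of the diagonal in $\Sigma\times\Sigma$.

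The form $\eta$ is invariant under exchange of the factors. It extends smoothly to the oriented real blow-up $\widehat X$ of the diagonal, a compact manifold whose boundary is the circle bundle of directions of $\Sigma$. It has integral $1$ on each of these circles. The form $d\eta$ extends smoothly to $\Sigma\times\Sigma$ and restricts to $-\omega$ on each slice $\Sigma\times\{y\}$. For tangent vectors $w$ at $x$ and $v$ at $y$ put
\[
 \beta(w,v)=d\eta\bigl((0,v),(w,0)\bigr)=-\beta(v,w).
\]
The $1$-form $\beta(\cdot,v)$ is closed, because $d\eta$ is closed and has the same restriction to all slices.

Let $f_\tau$ be a piecewise smooth Hamiltonian isotopy ending at $f$, and write $x_\tau=f_\tau(x)$. For $x\ne y$ define
\[
 k(x,y)=\int_{(x_\tau,y_\tau)}\eta+\iint_{\tau'<\tau}\beta(\dot x_{\tau'},\dot y_\tau)\,d\tau'\,d\tau .
\]
This function extends continuously to $\widehat X$, so it is bounded. We denote by $k^{(n)}$ its Birkhoff sums under $f\times f$.

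Let $p$ have period $q$. On the circle of directions at $p$, parametrized by $\eta$, the function $k^{(q)}$ is a constant plus the displacement of a lift of the circle map induced by $Df^q(p)$. By Poincar\'e's theory of the rotation number there is a number $\kappa(p)$, constant along the orbit, such that on this circle
\begin{equation}\label{E:self}
 |k^{(n)}-n\kappa(p)|\le1\qquad\text{whenever $q$ divides $n$.}
\end{equation}
Set $k(p,p)=\kappa(p)$ at periodic points and $k(x,x)=0$ elsewhere. For invariant signed measures put
\[
 L(\mu,\mu')=\iint k(x,y)\,d\mu(x)\,d\mu'(y).
\]

\begin{lem}\label{L:kernel}
{\rm(a)} Let $\mu$ be a smooth invariant $2$-form with $\int\mu=0$ and $\rho(\mu)=0$. Then $\mu$ has a primitive $\sigma$ such that $f^*\sigma-\sigma=dK$, where $K(x)=\int k(x,y)\,d\mu(y)$.

{\rm(b)} If $\rho(\mu)=0$, then $L(\mu,\mu')=L(\mu',\mu)$ for all $\mu'$.
\end{lem}

\begin{proof}
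(a) Let $\theta_y=d^c\cG(\cdot,y)$ and $\sigma=\int\theta_y\,d\mu(y)$. Then $\sigma$ is smooth and $d\sigma=\mu$. Let $X_\tau$ generate $f_\tau$. Apply Cartan's formula to $\eta$ and $f_\tau\times f_\tau$, and restrict to $\Sigma\times\{y\}$. For a closed form $\xi$ we have $f_\tau^*\xi=\xi+d\int_0^\tau\xi(\dot x_{\tau'})\,d\tau'$. Using this for $\xi=\beta(\cdot,\dot y_\tau)$, we obtain
\[
 f^*\theta_{f(y)}-\theta_y=d_xk(\cdot,y)-\int f_\tau^*\iota_{X_\tau}\omega\,d\tau+\int\beta(\cdot,\dot y_\tau)\,d\tau .
\]
All singularities are $O(1/\dist(x,y))$, so we may integrate against $\mu(y)$. The second term on the right does not depend on $y$ and drops out. The third, evaluated on $w$, gives $\langle\beta(w,\cdot),\rho(\mu)\rangle=0$.

(b) By antisymmetry, $k(x,y)-k(y,x)$ is the integral of $\beta(\dot x_{\tau'},\dot y_\tau)$ over all pairs $(\tau',\tau)$. This also holds for $x=y$, where both vanish. Its integral against $\mu(x)$ is zero because $\beta(\cdot,\dot y_\tau)$ is closed.
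\end{proof}

\subsection{Closing up invariant measures.}\label{SS:closing}
An arbitrary invariant measure cannot be added to an area form. We first replace it by rigid periodic orbits of a nearby map, taking care to keep the linking function under control. Fix $f$, its isotopy, and a finite atlas of convex Darboux charts that still cover $\Sigma$ after a fixed shrinking. We use two local modifications, made in the shrunken charts and depending on a small parameter $r$.

\textbf{Pushes.} Take orthonormal coordinates $(x_1,x_2)$ in which a given segment is $[0,\ell]\times\{0\}$. Fix once and for all a cutoff $\chi$ supported in $(-1,2)\times(-1,1)$ and equal to $1$ near $[0,1]\times\{0\}$. The time-one flow of $\ell x_2\,\chi(x_1/\ell,x_2/r)$ translates a neighborhood of one end of the segment to the other end. It is supported in a thin rectangle around the tripled segment, and it is affinely conjugate to an isotopy independent of $\ell$ and $r$.

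\textbf{Straightenings.} Let $p=0$ be a periodic point with return germ $R$, and let $A=DR(0)$. We modify the map by composing it with two local isotopies at $p$. The first is $x\mapsto\tau^{-1}AR^{-1}(\tau x)$. Its Hamiltonian is $O(|x|^3)$, and it changes the return germ to $A$. If $|\tr A|<2$, put $B=0$. Otherwise write $A=\pm\exp B$, where $B$ is traceless with real eigenvalues. The second isotopy is $\exp(-\tau B)$, with quadratic Hamiltonian. The new return germ is linear and is either elliptic or $\pm\mathrm{id}$, so the new map is rigid at the orbit.

We cut off both Hamiltonians by $\chi_r(x)=\chi_0(\log|x|/\log r)$, where $\chi_0$ increases from $0$ on $(-\infty,1]$ to $1$ on $[2,\infty)$. As $r\to0$, the first vector field tends to zero in $C^1$, and the second satisfies $DX(x)=-\chi_r(x)B+o(1)$ uniformly. Also, $\chi_r$ changes by $o(1)$ when $|x|$ changes by a bounded factor. If $|y|\le|x|$, then all but a fraction $O(\eps)$ of the segment $[y,x]$ lies outside the disk of radius $\eps|x|$. Integrating $DX$ along this segment gives
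\begin{equation}\label{E:slow}
 X(x)-X(y)=-\chi_r(x)B(x-y)+o(|x-y|).
\end{equation}
So, up to a uniform relative error $o(1)$, the vector $x-y$ evolves by $\exp(-\tau\lambda B)$, where $\lambda=\chi_r(x)$.

\begin{dfn}
Let $Z$ be a finite $f$-invariant set. A \emph{scheme} $D$ consists of:
\begin{itemize}
\item finitely many disjoint orbit segments $y,f(y),\dots,f^n(y)$ outside $Z$, the first $n$ points of each being distinct; all their points are called \emph{marked};
\item disjoint closed round disks outside $Z$, such that the two ends of each orbit segment lie in a common disk, within one tenth of its radius from the center;
\item orthogonal axes in each disk, for which the marked points in that disk have distinct abscissae and distinct ordinates.
\end{itemize}
The \emph{mesh} of $D$ is the maximum over its disks of the radius and of the radius divided by the distance to $Z$. The empty scheme is allowed.
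\end{dfn}

Given $D$, follow $f$ by pushes taking each $f^n(y)$ to $y$: first all the horizontal pushes, then all the vertical ones. For small $r$ the rectangles in each of these two groups are disjoint, and each push moves only its own point. Every orbit segment becomes a periodic orbit. Now straighten these orbits and the orbits in $Z$. We get a map $\varphi_{D,r}\in\Ham(\Sigma)$ that is rigid at the union $Y_D$ of $Z$ and the marked points. Its germ along $Y_D$ does not depend on $r$. Its isotopy is that of $f$ followed by the modifications, one at a time.

Two schemes $D,D'$ are \emph{compatible} if their marked points are distinct and no marked point of either lies on a tripled pushing segment of the other. In this case $\varphi_{D\cup D',r}$ is defined by performing the pushes of $D$, then those of $D'$, and then all the straightenings.

\begin{lem}\label{L:est}
Let $\varphi_j=\varphi_{D_j,r_j}$, where each $D_j$ is a scheme or a union of two compatible schemes, the mesh tends to $0$, and $r_j\to0$ is sufficiently small given $D_j$. Let $k_j,L_j$ be the linking function and pairing of $\varphi_j$.

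{\rm(a)} The functions $k$ and $k_j$ are bounded by a constant $C$ independent of $Z$ and of the schemes. We have $\varphi_j\to f$ uniformly, and $k_j\to k$ locally uniformly off the diagonal. For each closed $\xi$, the functions $F_\xi$ of $\varphi_j$ converge uniformly to that of $f$.

{\rm(b)} Let $o$ be the invariant probability measure on an orbit $O\subset Z$, and let $b_j$ be a thickening of $o$ supported within distance $r_j$ of $O$. If $\nu_j\in\cM(\varphi_j)$ converge to $\nu$, then $L_j(\nu_j,b_j)\to L(\nu,o)$. Also, $L(\cdot,o)$ is continuous on $\cM(f)$.
\end{lem}

\begin{proof}
(a) Each point is moved by at most four pushes and one straightening, along a path whose length tends uniformly to zero. This gives the convergence statements.

In a convex chart, $\eta-\frac1{2\pi}d\arg(x-y)$ is a smooth form plus the differential of a bounded function. So it remains to bound the net winding of $x-y$ during one modification. A push is affinely conjugate to a fixed isotopy, and a linear change of coordinates changes the winding by less than one turn. For a straightening use \eqref{E:slow}: the flow $\exp(-\tau\lambda B)$ has an invariant line, so it winds by less than half a turn.

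(b) Fix a multiple $n$ of the period and let $p\in O$. Suppose that $x_j\to p$ and that $y_j\ne x_j$ lies in the part of the support of $b_j$ near $p$. By the definition of the mesh, the modifications belonging to the marked points change the difference of these two points only by a relative error $o(1)$. During $n$ iterations, the distances of the points to $O$ change by bounded factors. After passing to a subsequence, the parameter $\lambda$ in \eqref{E:slow} therefore has the same limit at each passage through the straightening of $O$.

Along a further subsequence, the trajectory of the pair converges in $\widehat X$ to a trajectory of the linearized isotopy, with $\exp(-\tau\lambda B)$ inserted once in each period. If $B\ne0$, this insertion fixes an eigendirection of $A$, so it does not change the rotation number of the lifted circle map. As in \eqref{E:self}, we conclude that
\[
 \limsup_j|k_j^{(n)}(x_j,y_j)-n\kappa(p)|\le1 .
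\]
Put $u_j=\frac1n\int k_j^{(n)}(\cdot,y)\,db_j(y)$ and $u=\frac1n\int k^{(n)}(\cdot,y)\,do(y)$. By invariance, $L_j(\nu_j,b_j)=\int u_j\,d\nu_j$ and $L(\nu,o)=\int u\,d\nu$. Off $O$ the function $u$ is continuous and $u_j\to u$ locally uniformly. On a small neighborhood of each $p\in O$, both $u$ and $u_j$ (for large $j$) are within $2/n$ of $u(p)$. Hence $u$ and the $u_j$ with large $j$ are uniformly within $5/n$ of one continuous function. Both assertions follow on letting $n\to\infty$.
\end{proof}

We will repeatedly use the following fact. The mean of an integrable function with values in $\RR^N$ is a finite convex combination of its values on any prescribed set of full measure.

\begin{lem}\label{L:close}
Let $m_0,m_1\in\cM(f)$ have zero rotation vector. There are pairwise compatible schemes $D_j$ with mesh tending to $0$, and measures $m_{i,j}\in\cP(\varphi_{D_j,r})$ on $Y_{D_j}$, independent of small $r$, such that $m_{i,j}=m_i$ on $Z$ and $m_{i,j}\to m_i$.
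\end{lem}

\begin{proof}
Fix a dense sequence of continuous functions. The \emph{data} of a measure will be its mass, its rotation vector, and the integrals of the first $j$ functions. Using the ergodic decomposition, replace each $m_i|_{\Sigma\setminus Z}$ by a finite combination of ergodic measures on $\Sigma\setminus Z$ with the same data.

Choose disjoint disks of mesh less than $1/j$, one for each ergodic measure $\mu$ that occurs, centered at a point of its support. Let $U$ be the concentric open disk ten times smaller, and let $n(y)$ be the first return time to $U$. Kac's formula gives
\[
 \mu=\int_U\sum_{0\le l<n(y)}\delta_{f^l(y)}\,d\mu(y).
\]
Testing with closed forms that vanish on $U$ shows that $\rho(\mu)$ is the integral over $U$ of the homology class of the return trajectory, closed up inside $U$. So finitely many weighted return segments have, once closed up, the same data as $\mu$.

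Perturb their initial points slightly. This preserves masses and homology classes, and changes the test integrals by less than $1/j$. A generic perturbation makes the orbit segments disjoint from each other and from the marked points and tripled pushing segments of the earlier schemes. A generic choice of axes gives the remaining conditions.
\end{proof}

\subsection{Periodic orbits that link like the area.}

\begin{prop}\label{P:dual}
Let $f\in\Ham(\Sigma)$, and let $m_0,m_1\in\cM(f)$ have zero rotation vector. Then
\[
 \inf_{\nu\in\cP(f)}L(\nu-\omega,\,m_1-m_0)\le0 .
\]
\end{prop}

\begin{proof}
Fix $t\in(0,1)$ and put $\delta=t^2$. Let $Z$ be the finite invariant set of points having mass at least $\delta$ for $m_0$ or $m_1$. Take $D_j$ and $m_{i,j}$ from Lemma~\ref{L:close}. For a measure $m\in\cP(\varphi_{D,r})$ on $Y_D$ with thickening $b$, let $[D,r,m]$ denote the conjugacy class of $\varphi_{D,r}^{(1-t)\omega+tb}$. By Lemma~\ref{L:inflate}(b) we may take the support of $b$ as small as we like.

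\underline{Claim 1:} if $D'$ is compatible with $D$, or is empty, then
\[
 \cdist\bigl([D,r,m],[D\cup D',r',m]\bigr)\to0\qquad\text{as }r,r'\to0 .
\]
The two maps have the form $cf$ and $c'f$, where $c,c'$ are generated by Hamiltonians tending uniformly to zero. Let the first isotopy pause while the second performs its additional modifications. The two Hamiltonians then coincide near the trajectories of the points of $f(Y_D)$. So $(cf)^{-1}c'f$ is generated by a small Hamiltonian vanishing near $Y_D$, and Lemma~\ref{L:inflate}(b) proves the claim.

Choose $r_j$ so small that Lemma~\ref{L:est} applies to $\varphi_j=\varphi_{D_j,r_j}$, and that $g_{i,j}=[D_j,r_j,m_{i,j}]$ is within $1/j$ of $[D_j,r,m_{i,j}]$ for all $r\le r_j$. Let $b_{i,j}$ be a thickening of $m_{i,j}$ of radius at most $r_j$. Write $b'_{i,j}$ for its part at the marked points, and $m_i'=m_i|_{\Sigma\setminus Z}$. Then $b'_{i,j}\to m_i'$.

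All atoms of $m'_i$ are smaller than $\delta$. So there is a continuous $\zeta\colon\Sigma\times\Sigma\to[0,1]$, equal to $1$ near the diagonal, with $\int\zeta(x,y)\,dm_i'(y)<\delta$ for all $x$. The function $w_i(x)=\int((1-\zeta)k)(x,y)\,dm_i'(y)$ is continuous. Lemma~\ref{L:est}(a) gives, in the uniform norm,
\begin{equation}\label{E:diffuse}
 \Bigl\|\int k(\cdot,y)\,dm_i'(y)-w_i\Bigr\|\le C\delta,\qquad
 \Bigl\|\int k_j(\cdot,y)\,db'_{i,j}(y)-w_i\Bigr\|\le C\delta+o(1).
\end{equation}

\underline{Claim 2:} there is a $d$ such that $E_d(g_{i,j})\le6C\delta$ for $i=0,1$ and all large $j$.

For large $j\ne j'$ and very small $r$, compare $[D_j\cup D_{j'},r,m_{i,j}]$ with $[D_j\cup D_{j'},r,m_{i,j'}]$. They come from the same map, with two area forms whose parts at $Z$ can be taken equal. The second estimate in \eqref{E:diffuse} holds for the linking function of this map and for both thickenings. By Lemmas~\ref{L:kernel}(a) and~\ref{L:inflate}(a), the two classes are at distance at most $4C\delta+o(1)$. Claim~1 then gives
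\[
 \limsup_{j,j'\to\infty}\cdist(g_{i,j},g_{i,j'})\le4C\delta .
\]
Fix $j_0$ with $\cdist(g_{i,j_0},g_{i,j})\le5C\delta$ for all $j\ge j_0$, and choose $d$ with $E_d(g_{i,j_0})\le C\delta$. The claim follows because $E_d$ is $1$-Lipschitz.

Now consider the admissible forms
\[
 \Omega_{j,s}=(1-t)\omega+t\bigl((1-s)b_{0,j}+sb_{1,j}\bigr).
\]
Put $K_j=\int k_j(\cdot,y)\,d(b_{1,j}-b_{0,j})(y)$. Lemmas~\ref{L:kernel}(a) and~\ref{L:inflate}(a) give a path $h_s^{-1}\varphi_jh_s$ from $g_{0,j}$ to $g_{1,j}$ whose velocity of zero mean is $t(K_j\circ h_s-\int K_j\,d\Omega_{j,s})$. The map $h_s$ identifies $\cP_d(h_s^{-1}\varphi_jh_s)$ with $\cP_d(\varphi_j)$. By Proposition~\ref{P:Weyl} and Claim~2, for large $j$ there are $s_j$ and $\nu_j\in\cP_d(\varphi_j)$ with
\[
 t\int K_j\,d(\nu_j-\Omega_{j,s_j})\le13C\delta .
\]
Pass to a subsequence with $\nu_j\to\nu$ and $s_j\to s$. Then $\Omega_{j,s_j}$ converges to $\mu=(1-t)\omega+t((1-s)m_0+sm_1)$. Since $d$ does not depend on $j$, the measure $\nu$ is supported on $\Per_d(f)$. It is invariant and $\rho(\nu)=0$.

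Use Lemma~\ref{L:est}(b) for the parts of $b_{i,j}$ at $Z$, and \eqref{E:diffuse} for the rest. This gives
\[
 \limsup_j\Bigl|\int K_j\,d\nu_j-L(\nu,m_1-m_0)\Bigr|\le4C\delta,
\]
and the same bound holds for $\Omega_{j,s_j}$ and $\mu$. Finally $|L(\mu-\omega,m_1-m_0)|\le4Ct$. Altogether
\[
 L(\nu-\omega,m_1-m_0)\le\frac{13C\delta}t+8C\delta+4Ct\le25Ct .
\]
The measure $\nu$ is an average of periodic orbits. It can be replaced by a finite combination of them with the same rotation vector and the same value of $L(\cdot,m_1-m_0)$. As $t$ was arbitrary, the proposition follows.
\end{proof}

\section{Proof of Theorem~\ref{T:main} for the sphere}\label{S:Proof}

We first prove Theorem~\ref{T:braid}, on an arbitrary closed surface. The proof also shows that $\varphi$ is rigid at $P$, that $P$ carries a measure from $\cP(\varphi)$, and that $P$ may be required to contain a given finite invariant set.

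\begin{proof}[Proof of Theorem~\ref{T:braid}]
For $m,m'\in\cM(f)$, $\nu\in\cP(f)$ and a closed $1$-form $\xi$ put
\[
 \Phi(m,m';\nu,\xi)=L(m-m',\nu-\omega)+\langle\xi,\rho(m)-\rho(m')\rangle .
\]

\underline{Claim 1:} there are $\nu$ and $\xi$ with $\max_{m,m'}\Phi<\eps/3$.

The function $\Phi$ is affine in $(m,m')$ and in $(\nu,\xi)$. It is continuous in $(m,m')$, by Lemma~\ref{L:est}(b) and the continuity of $\int k(\cdot,y)\,d\omega(y)$. These variables range over a compact convex set. By the minimax theorem \cite{Fa}, it is enough to show that $\inf_{\nu,\xi}\Phi\le0$ for each fixed pair $m,m'$.

If $\rho(m)\ne\rho(m')$, the infimum is $-\infty$. Otherwise \eqref{R} provides $m''\in\cM(f)$ and $\lambda\in(0,1]$ such that
\[
 m_1=\lambda m+(1-\lambda)m'',\qquad m_0=\lambda m'+(1-\lambda)m''
\]
have zero rotation vector. By Lemma~\ref{L:kernel}(b) we have $\lambda\Phi=L(\nu-\omega,m_1-m_0)$, and Proposition~\ref{P:dual} proves the claim.

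Let $P$ be any finite invariant set containing the support of $\nu$. Let $\varphi_r$ be obtained from $f$ by straightening the orbits in $P$; this is the case of Section~\ref{SS:closing} with $Z=P$ and the empty scheme. It is isotopic to $f$ relative to $P$, and $\dist_H(f,\varphi_r)\to0$ as $r\to0$. Let $b_r$ be a thickening of $\nu$ of radius at most $r$. Add $\xi$ to the primitive of $b_r-\omega$ given by Lemma~\ref{L:kernel}(a). The resulting primitive $\sigma_r$ satisfies $\varphi_r^*\sigma_r-\sigma_r=dK_r$, where
\[
 K_r=\int k_r(\cdot,y)\,d(b_r-\omega)(y)+F_\xi .
\]

\underline{Claim 2:} for small $r$ we have $\int K_r\,d(m-m')<\eps/3$ for all $m,m'\in\cM(\varphi_r)$.

Otherwise take counterexamples with $r\to0$ that converge to measures $m,m'\in\cM(f)$. By Lemma~\ref{L:est} the integrals converge to $\Phi(m,m';\nu,\xi)$, contradicting Claim~1.

Fix such an $r$ with $\dist_H(f,\varphi_r)<\eps/3$, and put $\varphi=\varphi_r$. Let $g=\varphi\psi$, where $\psi$ is generated by a Hamiltonian $H_\tau$ stationary near $P$. Shrink the thickening to a form $b$ near whose support $H_\tau$ is locally constant. This adds an invariant form to $\sigma_r$ and does not change $K_r$. For $\Omega=\lambda\omega+(1-\lambda)b$, Lemma~\ref{L:inflate} gives
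\[
 \cdist(\varphi,\varphi^\Omega)<\frac\eps3,\qquad
 \cdist(\varphi^\Omega,g^\Omega)\le\lambda\int\osc H_\tau\,d\tau .
\]
For small $\lambda>0$ we get $\cdist(f,g^\Omega)<\eps$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main} for $S^2$]
On a closed surface topological entropy is lower semicontinuous in the Hofer metric \cite{AM}. So limits of integrable maps have zero entropy.

Conversely, let $f$ have zero entropy. Condition \eqref{R} holds because $H_1(S^2)=0$. Take $P$ and $\varphi$ from Theorem~\ref{T:braid}. A pseudo-Anosov piece in the isotopy class of $f$ relative to $P$ would force positive entropy \cite{Bo}, so there is none. Proposition~\ref{P:model} gives an integrable $g=\varphi\psi$. The Hamiltonian map $h^{-1}gh$ provided by Theorem~\ref{T:braid} is integrable and $\eps$-close to $f$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:pr}]
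Let $P$ consist of the two fixed points. Blowing them up gives a map of the closed annulus without interior periodic points. By Franks' theorems \cite{Fr1,Fr2}, a lift of this map has the same irrational rotation number $\alpha$ on both boundary circles. Both points are thus elliptic, and straightening does not change their derivatives.

Since the two rotation numbers agree, in Step~1 of Proposition~\ref{P:model} we can take a single annulus with constant twist function $\alpha$. Step~2 then gives a map $g=\varphi\psi$ smoothly conjugate to the rotation $R_\alpha$ by $2\pi\alpha$. By Theorem~\ref{T:braid}, $f$ is a Hofer limit of area-preserving maps smoothly conjugate to $R_\alpha$. An area form invariant under $R_\alpha$ is invariant under all rotations about its axis. The equivariant Moser theorem therefore makes the conjugacies area-preserving, hence Hamiltonian.

By bi-invariance of the metric, $\dist_H(f^n,\mathrm{id})=\dist_H(R_{n\alpha},\mathrm{id})$. The right side is at most $\dist(n\alpha,\ZZ)$.
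\end{proof}

\section{Adaptation for general surfaces}\label{S:Surf}

\subsection{Closed surfaces of positive genus.}
The proof of Theorem~\ref{T:main} above used the sphere only to verify \eqref{R}. It extends to all closed surfaces by the following statement.

\begin{prop}\label{P:R}
If $\Sigma$ is closed and $f\in\Ham(\Sigma)$ has zero entropy, then $f$ satisfies \eqref{R}.
\end{prop}

\subsubsection{Transverse foliations.}
We quote three results.

(i) By \cite{BCL,LC1}, the Hamiltonian isotopy is homotopic to a maximal isotopy $I$ of homeomorphisms. The complement $N$ of the set of points fixed throughout $I$ carries a non-singular oriented topological foliation $\cF$ such that each trajectory $I(x)$, $x\in N$, is homotopic in $N$, with fixed ends, to a path positively transverse to $\cF$. Concatenating these paths gives the \emph{transverse trajectory} of an orbit. In the universal cover of a component of $N$ the leaves are lines, and a transverse path meets each leaf at most once. The relation of being joined by a non-constant transverse path is open there.

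(ii) Two transverse paths in this cover \emph{intersect $\cF$-transversally} if they cross a common leaf, meet leaves $\Lambda_1^-,\Lambda_2^-$ before it and leaves $\Lambda_1^+,\Lambda_2^+$ after it, none of these four leaves separates two others, and the pairs $\{\Lambda_1^\pm\}$ and $\{\Lambda_2^\pm\}$ are linked in their cyclic order. If this happens for lifts of the transverse trajectories of two bi-recurrent points, possibly equal, then $f$ has positive entropy \cite[Theorem~36]{LT}.

(iii) Consider a homeomorphism isotopic to the identity on a closed surface of genus at least $2$, preserving a probability measure of full support and zero rotation vector. Then the rotation vector of every ergodic measure is a limit of rotation vectors of periodic orbits \cite[Theorem~A]{GLP}.

The conclusion of (iii) also holds for $f\in\Ham(T^2)$. Compose the isotopy with a contractible loop of translations so that it fixes a contractible fixed point. Blow up this point and double the surface. Statement (iii) applies to the resulting map in genus $2$, with the doubled area measure. The first homology is the direct sum of those of the two halves, so a periodic orbit with rotation vector near $(v,0)$, $v\ne0$, gives a periodic orbit of $f$ with rotation vector near $v$.

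\subsubsection{Proof of Proposition~\ref{P:R}.}
\underline{Step 1:} $\cF$ has no closed leaf, and every leaf meets every compact transverse path finitely many times. This is the gradient-like property of \cite{LC1}; we include the argument.

By the openness in (i), each $x\in N$ lies in a small disk $U_x$ such that every trajectory from $U_x$ to $U_x$, closed up inside $U_x$, is freely homotopic to a transverse loop through $x$. Consider the homology classes of first return loops that occur for a set of positive area in some $U_x$. Let $\mathcal C\subset H_1(\Sigma;\RR)$ be the convex cone they generate.

If $\mathcal C$ were not a linear subspace, some cohomology class would be non-negative on $\mathcal C$ and positive on a generator. It would then be non-negative on $\rho(y)$ for almost every $y$ and, by Kac's formula, positive on a set of positive area. This contradicts $\rho(\omega)=0$.

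Hence each $x\in N$ lies on a transverse loop $\Gamma_1$ that is part of a null-homologous combination $\sum\lambda_i\Gamma_i$ of transverse loops with $\lambda_i>0$. Intersection with this cycle defines a bounded function on its complement. Along a leaf this function is monotone, and it jumps by at least $\lambda_1$ at each crossing of $\Gamma_1$. So the leaf of $x$ is not closed, and every leaf meets a small flow box at $x$ in finitely many plaques. Step~1 follows by compactness.

\underline{Step 2:} suppose that \eqref{R} fails. Then some class $\xi$ is non-negative on the rotation set without vanishing on it. Since $\rho(\omega)=0$, we have $\langle\xi,\rho(y)\rangle=0$ for almost every $y$. On the other hand $\xi$ is positive on some ergodic measure, and by (iii) on some periodic point $z$. Necessarily $z\in N$.

The transverse trajectory of $z$ lifts to a line $\ell$ with $\ell(s+1)=T\ell(s)$, where $T$ is a deck transformation and $\langle\xi,T\rangle>0$. Let $\Lambda_s$ be the leaf through $\ell(s)$, and let $\cB=\bigcup_s\Lambda_s$. There are an integer $M$ and a disk $U\ni z$, with a lift $\tilde U$, such that the transverse trajectory of each point of $\tilde U$ meets all $\Lambda_s$, $0\le s\le3$, between the times $-M$ and $M$.

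Choose a bi-recurrent point $y\in U$ that is typical for area in both time directions. Thus $\langle\xi,\rho(y)\rangle=0$, and $y$ visits $U$ with positive frequency. Let $\gamma$ be the transverse trajectory of its lift in $\tilde U$. The set of times at which $\gamma$ lies in $\cB$ is an open interval. We claim that it is bounded.

Suppose that it is unbounded above; the other case is symmetric. At its $i$-th return to $U$ the lifted orbit lies in $S_i\tilde U$ for some deck transformation $S_i$, and $\langle\xi,S_i\rangle=o(i)$. Within time $M$ of this return, $\gamma$ crosses $S_i\Lambda_0$. So for large $i$ this leaf is some $\Lambda_s$ with $s\ge0$, and no leaf occurs for more than $2M+1$ values of $i$.

By Step~1, the strip $\cB$ contains only finitely many $T$-orbits of translates of $\Lambda_0$, and $\Lambda_0$ has trivial stabilizer. Hence $S_i=T^{a_i}R_i$ with $R_i$ in a finite set. The integers $a_i$ are bounded below and take each value a bounded number of times. Therefore $\limsup a_i/i>0$, which contradicts $\langle\xi,S_i\rangle=o(i)$.

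\underline{Step 3:} the path $\gamma$ thus enters $\cB$ through a boundary leaf $\Lambda^-$ and exits through a boundary leaf $\Lambda^+$. In between it meets the leaves $\Lambda_s$ with $s$ in an interval $(a,b)\supset[0,3]$, which is bounded by Step~1. Each of $\Lambda^\pm$ is disjoint from $\ell$.

If $\Lambda^-$ and $\Lambda^+$ lie on opposite sides of $\ell$, the pairs $\{\Lambda^-,\Lambda^+\}$ and $\{\Lambda_a,\Lambda_b\}$ are linked. Then $\gamma$ and $\ell$ intersect $\cF$-transversally. If they lie on the same side, the pair $\{\Lambda_{a+1},\Lambda^+\}$, met by $\gamma$, is linked with the pair $\{T\Lambda^-,\Lambda_b\}$, met by $T\gamma$. Then $\gamma$ and $T\gamma$ intersect $\cF$-transversally. In both cases (ii) gives positive entropy, a contradiction. \qed

\subsection{Surfaces with boundary.}\label{SS:boundary}
Collapse each boundary circle to a point $p_i$, turning an area-preserving collar into a punctured Darboux disk. This gives a closed surface $\Sigma'$ and an inclusion $\Ham(\Sigma)\subset\Ham(\Sigma')$ that preserves entropy and does not increase Hofer distances. So limits of integrable maps again have zero entropy.

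Let $f\in\Ham_{Ent}(\Sigma)$. We run the proof on $\Sigma'$ with all $p_i$ in $P$. Since $L$ is bounded, we may mix a small multiple of each $\delta_{p_i}$ into the measure $\nu$ of Section~\ref{S:Proof} without affecting Claim~1. As $f$ is the identity near $p_i$, no straightening is needed there. Choose the final thickening $b$ equal to $\omega$ near each $p_i$.

The primitive $\sigma$ used in Lemma~\ref{L:inflate}(a), after the averaging, is then closed near $p_i$. Subtracting the differential of a function supported where $\varphi$ is the identity makes it vanish near $p_i$ and does not change $K$. With $h_0=\mathrm{id}$, the diffeomorphisms $h_s$ are now the identity near all $p_i$. We obtain a path
\[
 f\ \rightsquigarrow\ \varphi\ \rightsquigarrow\ h_1^{-1}\varphi h_1\ \rightsquigarrow\ g'=h_1^{-1}gh_1
\]
of length less than $\eps$, whose velocity $H_s$ equals a constant $a_i(s)$ on a fixed small disk around $p_i$. On these disks the whole path is the identity, and the first integral of $g'$ is the squared radius.

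Normalize $a_1=0$. Let $\chi_i$ be a radial cutoff with values in $[0,1]$, supported in the $i$-th disk and equal to $1$ near $p_i$. The velocity $H_s-\sum_ia_i(s)\chi_i$ vanishes near all $p_i$, and its oscillation is no larger than that of $H_s$. It defines a path in $\Ham(\Sigma)$ of length less than $\eps$ starting at $f$. Its endpoint is $g'$ composed with radial twists in the small disks, so it preserves the same first integral. The squared radius at $p_i$ is a smooth collar coordinate on $\Sigma$. The integral is therefore a Morse function on $\Sigma$, locally constant and regular along the boundary. This completes the proof of Theorem~\ref{T:main}. \qed

\end{document}
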